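\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools,booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem*{unremark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bzero}{\mathbf{0}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\title[Isoperimetric sets in lattices]{Isoperimetric Sets in Lattices\\and Cascade Expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
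Let \(U\) be a finite generating set of \(\Z^d\), and put
\[
I(N)=\min_{\substack{S\subset\Z^d\\|S|=N}}\partial S,
\]
where \(\partial S\) is the vertex boundary or the edge boundary of \(S\) in the Cayley graph of \(U\). Ruzsa, and Barber and Erde, found the leading term of \(I(N)\), leaving its exact values open. We prove that, for every \(U\), all sufficiently large balls minimize the vertex boundary, and all sufficiently large dilates of the zonotope of \(U\) minimize the edge boundary. This determines \(I(N)\) at infinitely many \(N\) and reduces the error in the asymptotic formula to the optimal order \(N^{1-2/d}\).

The proof splits \(S\) along a regular subdivision and compares the cascade expansions of the parts. For example, when \(k\) is large, the maximum number of touching pairs among \(16k^3+15k^2+6k+1\) spheres of the face-centred cubic packing is
\[
96k^3+42k^2+6k.
\]
\end{abstract}
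\maketitle

\section{Introduction}\label{sec:introduction}
Let \(U=\{\bu_1,\ldots,\bu_m\}\) be a set of nonzero vectors generating \(\Z^d\) as a group, and put \(A=U\cup\{\bzero\}\). The Cayley graph of \(U\) has an arc from \(\bx\) to \(\bx+\bu\) for each \(\bu\in U\); undirected graphs correspond to \(U=-U\). The vertex boundary and the edge boundary of a finite set \(S\subset\Z^d\) are
\[
|(S+A)\setminus S|
\qquad\text{and}\qquad
\sum_{i=1}^m|(S+\bu_i)\setminus S|.
\]
We write \(\partial S\) for either quantity, and every statement applies to both unless one is specified. Let \(I(N)\) be the minimum of \(\partial S\) over \(N\)-point sets, and call \(S\) optimal if \(\partial S=I(|S|)\).

Each boundary has an associated set \(W\) and an operator \(D\) on polynomials:
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\toprule
Boundary&\(W\)&\(Dp(x)\)\\
\midrule
vertex&\(A\)&\(p(x+1)-p(x)\)\\
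edge&\(\{\bzero,\bu_1\}+\cdots+\{\bzero,\bu_m\}\)&\(p'(x)\)\\
\bottomrule
\end{tabular}
\end{center}
Put \(P=\conv W\) and \(\nu=\vol(P)\). In the edge case, \(P\) is the zonotope of \(U\). We write \(kW\) for the \(k\)-fold sumset and \(kP\) for the dilate. Thus \(kA\) is the ball of radius \(k\).

In 1995, Ruzsa~\cite{Ruzsa} proved for the vertex boundary that
\begin{equation}\label{eq:leading}
I(N)=(1+o(1))\,d\nu^{1/d}N^{1-1/d}.
\end{equation}
In 2018, Barber and Erde~\cite{BarberErde} proved \eqref{eq:leading} for the edge boundary. Barber, Erde, Keevash and Roberts~\cite{BEKR} reduced the relative error to \(O(N^{-1/(2d)})\) and showed that nearly optimal sets are close to translated dilates of \(P\).

These results leave open whether the dilates are themselves optimal. For \(d\ge2\), we know of exact solutions only for particular generating sets. We settle the question for every \(U\), and the same conclusion holds for the iterated neighbourhoods of any finite set.

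\begin{theorem}\label{thm:main}
Let \(T\subset\Z^d\) be finite and nonempty. Then \(T+kW\) is optimal for all sufficiently large \(k\). In particular, \(kW\) and \(kP\cap\Z^d\) are optimal for all sufficiently large \(k\).
\end{theorem}

\begin{corollary}\label{cor:balls}
There is \(k_0=k_0(U)\) such that, for all \(k\ge k_0\), all \(t\ge0\) and all finite \(S\subset\Z^d\),
\[
|S|\ge|kA|\quad\Longrightarrow\quad|S+tA|\ge|(k+t)A|.
\]
\end{corollary}

The size of \(T+kW\) is eventually a polynomial in \(k\). Theorem~\ref{thm:main} follows from a lower bound in which this polynomial is arbitrary.

\begin{theorem}\label{thm:polynomial}
Let \(p\) be a real polynomial of degree at most \(d\) whose coefficient of \(x^d\) is at most \(\nu\). For all sufficiently large integers \(k\) and all finite \(S\subset\Z^d\),
\[
|S|\ge p(k)\quad\Longrightarrow\quad\partial S\ge Dp(k).
\]
\end{theorem}

This also gives the true order of the error in \eqref{eq:leading}. Put \(w=\binom d2\nu\) in the vertex case and \(w=0\) in the edge case.

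\begin{theorem}\label{thm:second}
Let \(d\ge2\) and \(\lambda=(N/\nu)^{1/d}\). Then
\[
I(N)=d\nu\lambda^{d-1}+O_U(\lambda^{d-2}),
\qquad
\liminf_{N\to\infty}\frac{I(N)-d\nu\lambda^{d-1}}{\lambda^{d-2}}=w.
\]
\end{theorem}

\begin{corollary}\label{cor:plane}
Let \(d=2\), and suppose that some side of \(P\) contains no lattice point other than its endpoints. Then, for all \(N\) outside a set of density zero,
\[
I(N)=\bigl\lceil2\sqrt{\nu N}+w\bigr\rceil.
\]
\end{corollary}

Our starting point is an idea of Mou~\cite[Theorem~3.4]{Mou}. To count homothetic copies of a polytope in a point set, Mou takes a regular triangulation of the polytope and divides the point set into one part for each simplex. The parts are balanced by minimizing a convex function, and an exact bound for simplices is applied in each of them. We use the same partition to reduce \(\partial S\) to the boundaries defined by the standard basis.

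Two further steps are needed. First, the cells of our subdivision need not be unimodular, so each part must also be balanced among the cosets of a sublattice. Second, the parts are balanced only up to an error of order \(\partial S\), whereas we want an exact inequality. Lemma~\ref{lem:cascade} shows that an error of this order causes no loss when \(k\) is large.

\begin{unremark}
The threshold in Theorem~\ref{thm:main} must depend on \(U\); see Example~\ref{ex:threshold}. We do not give an explicit threshold, and we do not determine \(I(N)\) at every \(N\). Barber and Erde asked whether optimal sets of all sizes can be chosen nested. Briggs and Wells~\cite{BriggsWells} gave counterexamples for \(d=1\), and Strachan and Swanepoel~\cite{StrachanSwanepoel} gave counterexamples for the edge boundary in every dimension \(d\ge2\). By Theorem~\ref{thm:main}, an infinite nested sequence of optimal sets nevertheless exists for every \(U\).
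\end{unremark}

The vertex problem is closely related to counting translates of a pattern. For a finite set \(X\subset\R^n\), let \(t_X(N)\) be the largest number of translates of \(X\) contained in an \(N\)-point set. \'Abrego, Fern\'andez-Merchant and Llano~\cite{AFL} determined \(t_X\) when \(X\) is the vertex set of a simplex. For an arbitrary pattern we obtain infinitely many exact values.

\begin{corollary}\label{cor:translates}
If \(X\subset\R^n\) is finite and \(|X|\ge2\), then \(t_X(|(k+1)X|)=|kX|\) for all sufficiently large \(k\).
\end{corollary}

Earlier exact solutions for the vertex boundary include those of Macaulay~\cite{Macaulay} for the standard basis, Wang and Wang~\cite{WangWang} for the \(\ell_1\) graph, and Radcliffe and Veomett~\cite{RadcliffeVeomett} for the \(\ell_\infty\) graph. For the standard basis, the vertex case of Theorem~\ref{thm:main} follows from Gotzmann's theorem~\cite{Gotzmann} that Macaulay's bound is eventually attained. For the edge boundary, see~\cite{AhlswedeBezrukov,BollobasLeader} for the \(\ell_1\) graph and~\cite{Brass,Harborth,StrachanSwanepoel} for several planar graphs.

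Partitions of prescribed sizes by affine functions go back to Aurenhammer, Hoffmann and Aronov~\cite{AHA}. Petrache and Gomez~\cite{PetracheGomez} used semidiscrete optimal transport to prove sharp edge inequalities for certain periodic graphs. Triangulations and mixed subdivisions were used to produce distinct sums in~\cite{BMRSS,MatolcsiRuzsa}.

\section{Cascade expansions for simplices and cubes}\label{sec:cascade}

Write \(\partial_0\) for the boundary defined by the standard basis \(\be_1,\ldots,\be_d\). For \(1\le i\le d\), define a finite set \(\mathcal F_i\) of polynomials of degree \(i\), and a constant \(\rho\), as follows:
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{lll}
\toprule
Boundary&\(\mathcal F_i\)&\(\rho\)\\
\midrule
vertex&\(\bigl\{\binom xi\bigr\}\)&\(1/d!\)\\
edge&\(\{(x+1)^lx^{i-l}:0\le l<i\}\)&\(1\)\\
\bottomrule
\end{tabular}
\end{center}
A \emph{term of degree \(i\)} is a pair \((f,n)\), where \(f\in\mathcal F_i\) and \(n\) is a positive integer with \(f(n)>0\). Its value \(f(n)\) counts the points of an \(i\)-dimensional lattice simplex, or of a box whose sides differ by at most one. Every such term satisfies
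\begin{equation}\label{eq:ratio}
Df(n)\ge\frac{i}{n+1}\,f(n),
\end{equation}
since the ratio \(Df(n)/f(n)\) equals \(i/(n-i+1)\) in the vertex case and \(l/(n+1)+(i-l)/n\) in the edge case.

Given \(N\ge1\), subtract the largest value of a term of degree \(d\) not exceeding \(N\). Repeat with the remainder in degrees \(d-1,d-2,\ldots\) until nothing is left. This gives the \emph{cascade expansion}
\begin{equation}\label{eq:expansion}
N=\sum_{i=j}^df_i(n_i),
\qquad f_i\in\mathcal F_i,\quad n_d\ge\cdots\ge n_j\ge1.
\end{equation}
In the vertex case it is the canonical binomial expansion. We use the following classical result.

\begin{theorem}\label{thm:standard}
If \(N\) has the cascade expansion \eqref{eq:expansion}, then
\[
\min_{\substack{Y\subset\Z^d\\|Y|=N}}\partial_0Y=\sum_{i=j}^dDf_i(n_i).
\]
\end{theorem}

The vertex case is Macaulay's theorem~\cite{Macaulay} for monomials in \(d+1\) variables; see also~\cite{AFL}. The edge case is due to Ahlswede and Bezrukov~\cite{AhlswedeBezrukov}, and this form of the minimum appears in~\cite{AgnarssonLauria}.

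We next compare a bounded number of terms with a single polynomial. Only an upper bound on their arguments is required.

\begin{lemma}\label{lem:cascade}
Fix a real polynomial \(p\) and constants \(K,M\). The following holds for all sufficiently large integers \(k\). If \((f_1,n_1),\ldots,(f_s,n_s)\) are terms with \(s\le M\) and \(n_j\le k+K\) for every \(j\), then
\[
\sum_{j=1}^sf_j(n_j)\ge p(k)
\quad\Longrightarrow\quad
\sum_{j=1}^sDf_j(n_j)\ge Dp(k).
\]
\end{lemma}

\begin{proof}
Suppose that the implication fails for infinitely many \(k\). Passing to a subsequence, we may assume that \(s\) and \(f_1,\ldots,f_s\) are fixed, and that each integer \(k-n_j\ge-K\) either is constant or tends to infinity.

If \(k-n_j=c\) is constant, delete the \(j\)th term and replace \(p(x)\) by \(p(x)-f_j(x-c)\). Since \(D\) is linear and commutes with translations, the two inequalities are unchanged. We may therefore assume that \(k-n_j\to\infty\) for every remaining term. We distinguish two cases for the resulting polynomial \(p\).

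\noindent\textbf{Case i.} \(p\) is constant or has negative leading coefficient. Then \(Dp(k)\le0\) for large \(k\), while every \(Df_j(n_j)\) is positive. Hence the implication holds.

\noindent\textbf{Case ii.} \(p\) has degree \(r\ge1\) and positive leading coefficient. Then
\begin{equation}\label{eq:log-derivative}
Dp(k)=\frac rk\,p(k)\bigl(1+O(1/k)\bigr).
\end{equation}
The terms of degree less than \(r\) have total value \(O(k^{r-1})=O(p(k)/k)\). The terms of degree at least \(r\) therefore have total value at least \(p(k)(1-O(1/k))\). Put \(t=\min_j(k-n_j-1)\), so that \(t<k\) and \(t\to\infty\). Applying \eqref{eq:ratio} to the terms of degree at least \(r\) gives
\[
\begin{aligned}
\sum_jDf_j(n_j)
&\ge\frac r{k-t}\,p(k)\bigl(1-O(1/k)\bigr)\\
&\ge\frac rk\,p(k)\left(1+\frac{t-O(1)}k\right).
\end{aligned}
\]
By \eqref{eq:log-derivative}, this exceeds \(Dp(k)\) once \(t\) is large. Thus the implication holds in this case too, a contradiction.
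\end{proof}

\section{Regular subdivisions and balanced partitions}\label{sec:partition}

In the vertex case, put \(\ell=1\) and \(A_1=A\). In the edge case, put \(\ell=m\) and \(A_i=\{\bzero,\bu_i\}\). Then
\begin{equation}\label{eq:unified}
\partial S=\sum_{i=1}^\ell\bigl(|S+A_i|-|S|\bigr),
\qquad W=A_1+\cdots+A_\ell.
\end{equation}
Implied constants may depend on \(U\) and on the data described as fixed, but never on \(S\).

\begin{lemma}\label{lem:monotone}
The function \(I\) is nondecreasing.
\end{lemma}

\begin{proof}
Choose a linear functional that is injective on \(\Z^d\). Let \(\bx\) maximize it on \(S\), and let \(\ba_i\) maximize it on \(A_i\). Then \(\bx+\ba_i\notin(S\setminus\{\bx\})+A_i\). Hence deleting \(\bx\) increases no summand in \eqref{eq:unified}.
\end{proof}

\begin{lemma}\label{lem:slab}
Fix \(\bg\in\Z^d\), a nonzero \(\by\in\R^d\), and \(c\ge0\). For every finite \(S\subset\Z^d\) and every \(\theta\in\R\),
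\begin{align}
\#\{\bx\in S:\bx+\bg\notin S\}&=O(\partial S),\label{eq:shift}\\
\#\{\bx\in S:|\by\cdot\bx-\theta|\le c\}&=O(\partial S).\label{eq:slab}
\end{align}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:shift} is \(\sigma(\bg)=|(S+\bg)\setminus S|\). We have
\[
\sigma(-\bg)=\sigma(\bg),\qquad
\sigma(\bg+\bg')\le\sigma(\bg)+\sigma(\bg'),\qquad
\sigma(\bu_i)\le\partial S.
\]
Since \(U\) generates \(\Z^d\), this proves \eqref{eq:shift}.

Choose \(j\) with \(\by\cdot\be_j\ne0\). Each line parallel to \(\be_j\) contains \(O(1)\) lattice points of the slab in \eqref{eq:slab}. At most \(\sigma(\be_j)\) such lines meet \(S\), because each of them contains a point of \((S+\be_j)\setminus S\). This proves \eqref{eq:slab}.
\end{proof}

We recall the regular fine mixed subdivisions of \(P\); see~\cite{Triangulations,HuberSturmfels}. Fix generic weights \(\omega_i:A_i\to\R\). For \(\by\in\R^d\), let \(A_i(\by)\) be the set of points \(\ba\in A_i\) maximizing \(\by\cdot\ba-\omega_i(\ba)\). There are finitely many vectors \(\by_1,\ldots,\by_e\) for which the polytope
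\[
P_\tau=\conv A_1(\by_\tau)+\cdots+\conv A_\ell(\by_\tau)
\]
is \(d\)-dimensional. These polytopes tile \(P\), and genericity gives
\[
\sum_{i=1}^\ell\bigl(|A_i(\by_\tau)|-1\bigr)=d
\qquad(1\le\tau\le e).
\]
In the vertex case they are the simplices of a regular triangulation. In the edge case they are parallelepipeds, each spanned by \(d\) elements of \(U\).

Let \(\Lambda_\tau\) be the lattice generated by the \(d\) edge vectors at a vertex of \(P_\tau\), and let \(q_\tau\) be its index in \(\Z^d\). Then
\begin{equation}\label{eq:volumes}
\vol(P_\tau)=\rho q_\tau,\qquad\sum_{\tau=1}^e\rho q_\tau=\nu.
\end{equation}

\begin{proposition}\label{prop:partition}
For every finite nonempty \(S\subset\Z^d\), there are finite nonempty sets \(Y_1,\ldots,Y_s\subset\Z^d\), with \(s\le\nu/\rho\), such that
\[
\sum_{j=1}^s|Y_j|=|S|,\qquad
\sum_{j=1}^s\partial_0Y_j\le\partial S,\qquad
|Y_j|\le\frac\rho\nu\,|S|+O(\partial S).
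\]
\end{proposition}

\begin{proof}
Put \(N=|S|\) and \(\alpha_\tau=\rho q_\tau/\nu\), so that \(\sum_\tau\alpha_\tau=1\).

\smallskip\noindent\emph{The partition.}
Following~\cite[Theorem~3.4]{Mou}, but with unequal shares, consider
\[
\Phi(\mathbf h)=\sum_{\bx\in S}\max_{1\le\tau\le e}(\by_\tau\cdot\bx+h_\tau)-N\sum_{\tau=1}^e\alpha_\tau h_\tau.
\]
Adding a constant to every \(h_\tau\) leaves \(\Phi\) unchanged. On the hyperplane \(\sum_\tau\alpha_\tau h_\tau=0\), the function \(\Phi\) differs from \(N\max_\tau h_\tau\) by a bounded amount, and so it tends to infinity with \(\mathbf h\). Hence \(\Phi\) has a minimizer on \(\R^e\). Fix one, and put \(\varphi_\tau(\bx)=\by_\tau\cdot\bx+h_\tau\).

Assign \(\bx\in S\) to \(S_\tau\) if \(\tau\) is the least index maximizing \(\varphi_\tau(\bx)\). Let \(N_\tau\) count the points of \(S\) at which \(\tau\) is the only maximizing index. Lowering \(h_\tau\) by a small \(\varepsilon>0\) changes \(\Phi\) by \(\varepsilon(\alpha_\tau N-N_\tau)\), so \(N_\tau\le\alpha_\tau N\). Every other point of \(S_\tau\) lies on a hyperplane \(\varphi_\tau=\varphi_{\tau'}\) with \(\tau'\ne\tau\). Its normal \(\by_\tau-\by_{\tau'}\) is nonzero and independent of \(S\). Thus \eqref{eq:slab} gives
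\begin{equation}\label{eq:cell-size}
|S_\tau|\le\alpha_\tau N+O(\partial S).
\end{equation}

\smallskip\noindent\emph{The cosets.}
Fix \(\bg\in\Z^d\), and let \(\bx\in S_\tau\) satisfy \(\bx+\bg\notin S_\tau\). Either \(\bx+\bg\notin S\), or \(\bx+\bg\in S_{\tau'}\) for some \(\tau'\ne\tau\). In the second case,
\[
0\le\varphi_\tau(\bx)-\varphi_{\tau'}(\bx)\le|(\by_\tau-\by_{\tau'})\cdot\bg|.
\]
By Lemma~\ref{lem:slab}, there are \(O(\partial S)\) such points \(\bx\) in all. Letting \(\bg\) run through a fixed set of coset representatives for \(\Lambda_\tau\), we obtain
\[
|S_\tau\cap C|\le|S_\tau\cap C'|+O(\partial S)
\]
for any two cosets \(C,C'\) of \(\Lambda_\tau\). Averaging over \(C'\) and using \eqref{eq:cell-size} gives
\begin{equation}\label{eq:piece-size}
|S_\tau\cap C|\le\frac{|S_\tau|}{q_\tau}+O(\partial S)\le\frac\rho\nu\,N+O(\partial S).
\end{equation}

\smallskip\noindent\emph{The boundaries.}
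Let \(\tau<\tau'\), \(\bx\in S_\tau\) and \(\bx'\in S_{\tau'}\). The assignment rule gives \(\varphi_\tau(\bx)\ge\varphi_{\tau'}(\bx)\) and \(\varphi_{\tau'}(\bx')>\varphi_\tau(\bx')\). Hence
\[
(\by_\tau-\by_{\tau'})\cdot(\bx-\bx')>0.
\]
If \(\ba\in A_i(\by_\tau)\) and \(\ba'\in A_i(\by_{\tau'})\), adding the two inequalities that express their maximality gives
\[
(\by_\tau-\by_{\tau'})\cdot(\ba-\ba')\ge0.
\]
It follows that \(\bx+\ba\ne\bx'+\ba'\). For each \(i\), the sets \(S_\tau+A_i(\by_\tau)\) are therefore disjoint subsets of \(S+A_i\). Moreover, \(A_i(\by_\tau)\) lies in a single coset of \(\Lambda_\tau\), so distinct cosets \(C\) give disjoint sets \((S_\tau\cap C)+A_i(\by_\tau)\). By \eqref{eq:unified},
\begin{equation}\label{eq:superadditive}
\partial S\ge\sum_{\tau=1}^e\ \sum_{C\in\Z^d/\Lambda_\tau}\ \sum_{i=1}^\ell
\Bigl(\bigl|(S_\tau\cap C)+A_i(\by_\tau)\bigr|-|S_\tau\cap C|\Bigr).
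\end{equation}

Identify \(C\) with \(\Z^d\) using the \(d\) edge vectors that generate \(\Lambda_\tau\); in the edge case, take them to be elements of \(U\). Let \(Y_{\tau,C}\) be the image of \(S_\tau\cap C\). The innermost sum in \eqref{eq:superadditive} is then \(\partial_0Y_{\tau,C}\), since an index \(i\) with \(|A_i(\by_\tau)|=1\) contributes zero. By \eqref{eq:volumes}, there are \(\nu/\rho\) pairs \((\tau,C)\). The nonempty sets \(Y_{\tau,C}\) have the required properties by \eqref{eq:piece-size} and \eqref{eq:superadditive}.
\end{proof}

\section{Exact bounds for Cayley graphs}\label{sec:exact}

\begin{proof}[Proof of Theorem~\ref{thm:polynomial}]
We may assume that \(p\) is nonconstant with positive leading coefficient, since otherwise \(Dp(k)\le0\) for large \(k\). By Lemma~\ref{lem:monotone}, it suffices to treat \(|S|=\lceil p(k)\rceil\). Suppose that \(\partial S<Dp(k)\). Then
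\[
|S|\le\nu k^d+O(k^{d-1}),\qquad\partial S=O(k^{d-1}),
\]
with constants depending on \(p\). The sets \(Y_1,\ldots,Y_s\) of Proposition~\ref{prop:partition} therefore satisfy
\[
|Y_j|\le\rho k^d+O(k^{d-1}).
\]

Take the cascade expansion of each \(|Y_j|\), and let \((f,n)\) be its term of degree \(d\). If \(n\ge d\), then
\[
\rho(n-d)^d\le f(n)\le\rho k^d+O(k^{d-1}).
\]
Hence \(n\le k+K\) for a constant \(K\) depending only on \(U\) and \(p\). By \eqref{eq:expansion}, the same bound holds for the arguments of all the other terms.

Together, the expansions contain at most \(d\nu/\rho\) terms, and their values sum to \(|S|\ge p(k)\). Summing over all these terms, Theorem~\ref{thm:standard} and Lemma~\ref{lem:cascade} give, for large \(k\),
\[
\partial S\ge\sum_{j=1}^s\partial_0Y_j\ge\sum_{(f,n)}Df(n)\ge Dp(k).
\]
This contradicts the choice of \(S\).
\end{proof}

We now show that the bound is attained. We use Nathanson's extension~\cite{Nathanson} of a theorem of Khovanskii~\cite{Khovanskii}: for finite nonempty subsets \(T,A_1,\ldots,A_\ell\) of an abelian group, there is a polynomial \(q\) such that
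\begin{equation}\label{eq:nathanson}
|T+k_1A_1+\cdots+k_\ell A_\ell|=q(k_1,\ldots,k_\ell)
\end{equation}
whenever all the \(k_i\) are sufficiently large.

\begin{lemma}\label{lem:growth}
Let \(T\subset\Z^d\) be finite and nonempty. There is a polynomial \(p\) satisfying the hypothesis of Theorem~\ref{thm:polynomial} such that, for all sufficiently large \(k\),
\[
|T+kW|=p(k),\qquad\partial(T+kW)=Dp(k).
\]
\end{lemma}

\begin{proof}
Take \(q\) from \eqref{eq:nathanson}, and put \(p(x)=q(x,\ldots,x)\). Then \(|T+kW|=p(k)\) for large \(k\). Since \(T+kW\) lies within bounded distance of \(kP\), we have \(p(k)\le\nu k^d+O(k^{d-1})\). This gives the required bounds on the degree and the coefficient of \(x^d\).

By \eqref{eq:unified},
\[
\partial(T+kW)=\sum_{i=1}^\ell\bigl(q(k,\ldots,k+1,\ldots,k)-q(k,\ldots,k)\bigr),
\]
where \(k+1\) is in position \(i\). In the vertex case, this is \(p(k+1)-p(k)\).

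In the edge case, \(|k_iA_i|=k_i+1\). The left side of \eqref{eq:nathanson} is therefore \(O(k_i)\) when the other variables are fixed, so \(q\) has degree at most one in each variable. Each difference above is thus a partial derivative of \(q\), and their sum is \(p'(k)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion follows from Theorem~\ref{thm:polynomial} and Lemma~\ref{lem:growth}. Taking \(T=\{\bzero\}\) gives \(kW\). For the dilates, it suffices to prove
\begin{equation}\label{eq:dilates}
kP\cap\Z^d=\bigl((k-1)P\cap\Z^d\bigr)+W\qquad(k\ge d+1),
\end{equation}
since we may then take \(T=dP\cap\Z^d\). The right side is contained in the left. Conversely, let \(\bx\in kP\cap\Z^d\).

In the vertex case, Carath\'eodory's theorem gives \(\bx=\sum_{j=0}^dt_j\ba_j\) with \(\ba_j\in A\), \(t_j\ge0\) and \(\sum_jt_j=k\). Some \(t_j\) is at least one, and then \(\bx-\ba_j\in(k-1)P\).

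In the edge case, write \(\bx=\sum_it_i\bu_i\) with \(0\le t_i\le k\). Subtracting every \(\bu_i\) for which \(t_i\ge1\) gives a point of \((k-1)P\).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:balls} and~\ref{cor:translates}]
If \(k\) is large and \(|S|\ge|kA|\), then Lemma~\ref{lem:monotone} and Theorem~\ref{thm:main} give
\begin{equation}\label{eq:one-step}
|S+A|\ge|S|+|(k+1)A|-|kA|.
\end{equation}
Corollary~\ref{cor:balls} follows by induction on \(t\).

For Corollary~\ref{cor:translates}, translate \(X\) so that \(\bzero\in X\). Identify the group generated by \(X\) with some \(\Z^d\), and take \(A=X\). The set \((k+1)X\) contains at least \(|kX|\) translates of \(X\).

Conversely, let \(S\subset\R^n\) be finite with \(|S|>|kX|\). Split \(S\) among the cosets of the group, and translate the parts to widely separated positions in the group itself. This preserves both \(|S|\) and \(|S+X|\), so \eqref{eq:one-step} gives \(|S+X|>|(k+1)X|\). Hence no set of \(|(k+1)X|\) points contains more than \(|kX|\) translates.
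\end{proof}

\section{Bounds at every cardinality and examples}\label{sec:examples}

Let \(L(k)=|kP\cap\Z^d|\) be the Ehrhart polynomial of \(P\), whose leading term is \(\nu k^d\). By \eqref{eq:dilates}, Lemma~\ref{lem:growth} and Theorem~\ref{thm:main},
\begin{equation}\label{eq:ehrhart}
I(L(k))=\partial(kP\cap\Z^d)=DL(k)
\end{equation}
for all sufficiently large \(k\).

\begin{proof}[Proof of Theorem~\ref{thm:second}]
For real \(\theta\), put \(p_\theta(x)=\nu(x+\theta)^d\). Then
\[
Dp_\theta(k)=d\nu(k+\theta)^{d-1}+w(k+\theta)^{d-2}+O(k^{d-3}).
\]

Fix a positive integer \(J\). Given \(N\), choose an integer \(k\) and \(\theta\in\{0,1/J,\ldots,(J-1)/J\}\) with \(0\le\lambda-k-\theta<1/J\). Then \(N\ge p_\theta(k)\). Applying Theorem~\ref{thm:polynomial} to these \(J\) polynomials gives, for large \(N\),
\[
I(N)\ge d\nu\lambda^{d-1}+\left(w-\frac{d(d-1)\nu}J\right)\lambda^{d-2}-O(\lambda^{d-3}).
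\]
Since \(J\) is arbitrary, the limit inferior is at least \(w\).

Now choose \(\theta\) so that \(L-p_\theta\) has degree at most \(d-2\). For \(N=L(k)\), we have \(\lambda=k+\theta+O(1/k)\), and \eqref{eq:ehrhart} gives
\[
I(N)=d\nu\lambda^{d-1}+w\lambda^{d-2}+O(\lambda^{d-3}).
\]
Thus the limit inferior equals \(w\).

For general \(N\), take the least \(k\) with \(L(k)\ge N\). Then \(k=\lambda+O(1)\), and Lemma~\ref{lem:monotone} gives
\[
I(N)\le DL(k)=d\nu\lambda^{d-1}+O(\lambda^{d-2}).\qedhere
\]
\end{proof}

\begin{unremark}
In the vertex case \(w>0\), so the error in Theorem~\ref{thm:second} has order exactly \(\lambda^{d-2}\) for every \(U\). In the edge case, this order is attained by the standard basis. Indeed, for \(N=k^d+j^{d-1}\) with \(j=\lfloor k/2\rfloor\), Theorem~\ref{thm:standard} gives
\[
I(N)-d\lambda^{d-1}=(d-1)j^{d-2}(1-j/k)+O(k^{d-3}).
\]
\end{unremark}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
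Theorem~\ref{thm:second} gives \(I(N)\ge2\sqrt{\nu N}+w-o(1)\).

For the upper bound, let \(\boldsymbol\eta\) be the primitive integer outer normal of the given side. For a lattice polygon \(Q\) and an integer \(r\ge0\), let \(Q^{(r)}\) consist of the lattice points \(\bx\in Q\) with \(\boldsymbol\eta\cdot\bx\le\max_Q\boldsymbol\eta-r\). Thus the top \(r\) rows are removed. Put \(P_i=\conv A_i\). For \(0\le r<2\nu\) and large \(k\), put \(S=(kP)^{(r)}\). Then
\[
|S|=L(k)-rk+O(1),\qquad S+A_i\subseteq(kP+P_i)^{(r)}.
\]

Let \(c_i\) be the lattice length of the face of \(P_i\) with outer normal \(\boldsymbol\eta\). By hypothesis, \(\sum_ic_i=1\). The polygons \(kP\) and \(kP+P_i\) have the same edge directions, and their sides with normal \(\boldsymbol\eta\) have lattice lengths \(k\) and \(k+c_i\). Each of the top \(r\) rows of \(kP+P_i\) therefore has exactly \(c_i\) more points than the corresponding row of \(kP\). As in the proof of \eqref{eq:dilates}, we also have \((kP+P_i)\cap\Z^2=(kP\cap\Z^2)+A_i\). Hence \eqref{eq:ehrhart} gives
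\[
\partial S\le DL(k)-r=2\sqrt{\nu|S|}+w+O(1/k).
\]

Since \(DL(k)-DL(k-1)=2\nu\), the numbers \(DL(k)-r\) include every large integer. Lemma~\ref{lem:monotone} now gives
\[
I(N)\le\bigl\lceil2\sqrt{\nu N}+w+o(1)\bigr\rceil.
\]
The sequence \(2\sqrt{\nu N}+w\) is equidistributed modulo one, so the two terms \(o(1)\) affect only a set of density zero.
\end{proof}

We end with an explicit formula and an example concerning the threshold.

\begin{example}\label{ex:fcc}
For all sufficiently large \(k\), the maximum number of touching pairs among
\[
N=16k^3+15k^2+6k+1
\]
spheres of the face-centred cubic packing is \(96k^3+42k^2+6k\). Truncated octahedra attain these values.
\end{example}

\begin{proof}
Identify the lattice of centres with \(\{\bx\in\Z^4:\sum_ix_i=0\}\), and take \(U=\{\be_i-\be_j:i<j\}\). A set \(S\) has \(6|S|-\partial S\) touching pairs, where \(\partial\) is the edge boundary.

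The zonotope \(P\) is a truncated octahedron. The coefficient of \(k^i\) in its Ehrhart polynomial counts the forests with \(i\) edges on four labelled vertices~\cite{Stanley}. Thus \(L(k)=16k^3+15k^2+6k+1\), and \eqref{eq:ehrhart} gives the maximum \(6L(k)-L'(k)\).
\end{proof}

\begin{example}\label{ex:threshold}
Let \(d=1\) and \(U=\{1,n-1,n\}\), where \(n\ge4\). The ball of radius \(n-3\) does not minimize the vertex boundary.
\end{example}

\begin{proof}
Since \(A=\{0,1\}+\{0,n-1\}\), we have \(|kA|=(k+1)^2\) for \(k\le n-2\). The ball of radius \(n-3\) therefore has boundary \(2n-3\). An interval of the same size has boundary at most \(n<2n-3\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFL} B.~M. \'Abrego, S. Fern\'andez-Merchant and B. Llano, \emph{An inequality for Macaulay functions}, Integers \textbf{11} (2011).

\bibitem{AgnarssonLauria} G. Agnarsson and K. Lauria, \emph{Extremal subgraphs of the \(d\)-dimensional grid graph}, arXiv:1302.6517.

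\bibitem{AhlswedeBezrukov} R. Ahlswede and S.~L. Bezrukov, \emph{Edge isoperimetric theorems for integer point arrays}, Appl. Math. Lett. \textbf{8} (1995), 75--80.

\bibitem{AHA} F. Aurenhammer, F. Hoffmann and B. Aronov, \emph{Minkowski-type theorems and least-squares clustering}, Algorithmica \textbf{20} (1998), 61--76.

\bibitem{BarberErde} B. Barber and J. Erde, \emph{Isoperimetry in integer lattices}, Discrete Anal. (2018), Paper No.~7.

\bibitem{BEKR} B. Barber, J. Erde, P. Keevash and A. Roberts, \emph{Isoperimetric stability in lattices}, Proc. Amer. Math. Soc. \textbf{151} (2023).

\bibitem{BollobasLeader} B. Bollob\'as and I. Leader, \emph{Edge-isoperimetric inequalities in the grid}, Combinatorica \textbf{11} (1991), 299--314.

\bibitem{BMRSS} K.~J. B\"or\"oczky, M. Matolcsi, I.~Z. Ruzsa, F. Santos and O. Serra, \emph{Triangulations and a discrete Brunn--Minkowski inequality in the plane}, arXiv:1812.04117.

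\bibitem{Brass} P. Brass, \emph{Erd\H{o}s distance problems in normed spaces}, Comput. Geom. \textbf{6} (1996), 195--214.

\bibitem{BriggsWells} J. Briggs and C. Wells, \emph{Phase transitions in isoperimetric problems on the integers}, preprint (2024).

\bibitem{Triangulations} J.~A. De Loera, J. Rambau and F. Santos, \emph{Triangulations: Structures for Algorithms and Applications}, Springer, 2010.

\bibitem{Gotzmann} G. Gotzmann, \emph{Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines graduierten Ringes}, Math. Z. \textbf{158} (1978), 61--70.

\bibitem{Harborth} H. Harborth, \emph{L\"osung zu Problem 664A}, Elem. Math. \textbf{29} (1974), 14--15.

\bibitem{HuberSturmfels} B. Huber and B. Sturmfels, \emph{A polyhedral method for solving sparse polynomial systems}, Math. Comp. \textbf{64} (1995), 1541--1555.

\bibitem{Khovanskii} A.~G. Khovanskii, \emph{Newton polyhedron, Hilbert polynomial, and sums of finite sets}, Funct. Anal. Appl. \textbf{26} (1992), 276--281.

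\bibitem{Macaulay} F.~S. Macaulay, \emph{Some properties of enumeration in the theory of modular systems}, Proc. London Math. Soc. \textbf{26} (1927), 531--555.

\bibitem{MatolcsiRuzsa} M. Matolcsi and I.~Z. Ruzsa, \emph{Sumsets and the convex hull}, in Additive Number Theory, Springer, 2010, 221--227.

\bibitem{Mou} S. Mou, \emph{Homothetic copies of polytopes and binomial barcodes}, arXiv preprint (November 2026).

\bibitem{Nathanson} M.~B. Nathanson, \emph{Growth of sumsets in abelian semigroups}, Semigroup Forum \textbf{61} (2000), 149--153.

\bibitem{PetracheGomez} M. Petrache and M. Gomez, \emph{Sharp discrete isoperimetric inequalities in periodic graphs via discrete PDE and semidiscrete optimal transport}, preprint (2020).

\bibitem{RadcliffeVeomett} A.~J. Radcliffe and E. Veomett, \emph{Vertex isoperimetric inequalities for a family of graphs on \(\Z^k\)}, Electron. J. Combin. \textbf{19} (2012).

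\bibitem{Ruzsa} I.~Z. Ruzsa, \emph{Sets of sums and commutative graphs}, Studia Sci. Math. Hungar. \textbf{30} (1995), 127--148.

\bibitem{Stanley} R.~P. Stanley, \emph{Decompositions of rational convex polytopes}, Ann. Discrete Math. \textbf{6} (1980), 333--342.

\bibitem{StrachanSwanepoel} C. Strachan and K. Swanepoel, \emph{Edge isoperimetry of lattices}, preprint (2025).

\bibitem{WangWang} D.-L. Wang and P. Wang, \emph{Discrete isoperimetric problems}, SIAM J. Appl. Math. \textbf{32} (1977), 860--870.

\end{thebibliography}
\end{document}
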